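\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}

\title[Joinings of unipotent flows in infinite volume]
{Joinings and isomorphism rigidity for unipotent flows on hyperbolic
3--manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


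\keywords{unipotent flow, joining, Burger--Roblin measure, Kleinian group,
return times, Palm measure, infinite ergodic theory}

\begin{abstract}
We classify the joinings of one--parameter unipotent flows on the frame bundles
of hyperbolic $3$--manifolds of infinite volume, with respect to their
Burger--Roblin measures. We assume that the critical exponents exceed $1$ and
that the Bowen--Margulis--Sullivan measures are finite, as they are for
geometrically finite manifolds. Every ergodic joining then comes from a common
finite cover, up to a horospherical translation and a reversal of orientation.
In particular the flow, as an abstract measurable system, determines the
manifold up to isometry. This fails for exponents less than $1$. Such rigidity
was known for the action of the whole two--dimensional horospherical group, by
work of Flaminio and Spatzier and of Mohammadi and Oh.
\end{abstract}

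\maketitle

\section{Introduction}

Let $\Gamma$ be a torsion--free, nonelementary discrete subgroup of
$G=\PSL_2(\C)$ with critical exponent $\delta$, so that
$X=\Gamma\backslash G$ is the frame bundle of the hyperbolic manifold
$\Gamma\backslash\HH^3$. For $z\in\C$, $t\in\R$ and $w\in\C^*$ put
\[
n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad u_t=n_t,\qquad
D_w=\begin{pmatrix}w^{1/2}&0\\0&w^{-1/2}\end{pmatrix},
\]
and let $N=\{n_z\}$ and $P=\{D_wn_z\}$. The {\em unipotent flow} is
$x\mapsto xu_t$. Its orbits are lines inside the orbits of the horospherical
group $N$, and the frame flow $x\mapsto xD_{e^s}$ rescales both, since
\begin{equation}\label{e:comm}
n_zD_w=D_wn_{z/w}.
\end{equation}

In finite volume, all isomorphisms and ergodic joinings of unipotent flows are
algebraic. Ratner proved this for horocycle flows in \cite{Ra82},
\cite{Ra83}, and in general it follows from her measure classification
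\cite{Ra91}. Extending this theory to infinite volume is a largely open
problem; see \cite{Oh10} and the introduction of \cite{MO16}.

There the role of Haar measure is shared by two measures: the
{\em Bowen--Margulis--Sullivan measure} $\wh m$, invariant under the frame
flow, and the {\em Burger--Roblin measure} $m$, invariant under $N$
(\cite{Su79}, \cite{Bu90}, \cite{Ro03}). We call $\Gamma$ {\em admissible} if
\[
\Gamma\text{ is not a lattice},\qquad \wh m\text{ is finite},\qquad
\delta>1 .
\]
Finiteness of $\wh m$ holds for every geometrically finite group \cite{Su84}.
The condition $\delta>1$ makes $\Gamma$ Zariski dense in the real algebraic
group $G$ \cite[\S2]{MO15}. We rely on the following theorem:
\begin{equation}\label{e:erg}
\text{\em for admissible $\Gamma$, the flow $(X,m,u_t)$ is ergodic.}
\end{equation}
It is due to Mohammadi and Oh \cite{MO15} for convex cocompact groups, and to
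Maucourant and Schapira \cite[Theorem 1.3]{MS19} in general.

\smallskip

The rigidity theorems available in this setting concern the whole group $N$.
Flaminio and Spatzier \cite{FS90} extended Ratner's isomorphism theorem to
horospherical foliations. Mohammadi and Oh \cite{MO16} classified the joinings
of the $N$--actions for Zariski dense geometrically finite groups; see Warren
\cite{Wa19} for higher dimensions and Pan \cite{Pa18} for abelian covers of
surfaces. For the flow $u_t$ alone it was, to our knowledge, not known whether
two such flows can be isomorphic without the manifolds being isometric. We
answer this by classifying all joinings.

\begin{defi}
Let $\Gamma_1,\Gamma_2$ be admissible. A {\em joining} is a Borel measure on
$X_1\times X_2$ which is invariant under $(x,y)\mapsto(xu_t,yu_t)$, and whose
marginals are positive finite multiples of $m_1$ and $m_2$.
\end{defi}

Here are the algebraic examples. Let $\vartheta:G\to G$ be either the identity
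or complex conjugation of the entries; both fix every $u_t$. Let $k\in G$ be
such that $\Gamma_1$ and $\vartheta(k^{-1}\Gamma_2k)$ are commensurable, let
$\Gamma_0$ be their intersection, and let $z\in\C$. We push the Burger--Roblin
measure of $\Gamma_0$ forward by
\begin{equation}\label{e:cover}
\Gamma_0g\longmapsto\bigl(\Gamma_1g,\ \Gamma_2k\,\vartheta(g)\,n_z\bigr).
\end{equation}
The result is a joining, which is ergodic by \eqref{e:erg} applied to
$\Gamma_0$. We call its positive multiples {\em finite cover joinings}.

\begin{theo}\label{t:main}
{\em (Classification of joinings)}
If $\Gamma_1$ and $\Gamma_2$ are admissible, then every ergodic joining of
$(X_1,m_1,u_t)$ and $(X_2,m_2,u_t)$ is a finite cover joining.
\end{theo}

\begin{cor}\label{c:iso}
{\em (Isomorphism rigidity)} Let $\Gamma_1,\Gamma_2$ be admissible.

\noindent$(i)$ The two flows have a joining if and only if
$\Gamma_1\backslash\HH^3$ and $\Gamma_2\backslash\HH^3$ have isometric finite
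covers.

\noindent$(ii)$ Every measure class preserving isomorphism $\psi:X_1\to X_2$ of
the two flows is a.e.\ of the form
$\psi(\Gamma_1g)=\Gamma_2k\,\vartheta(g)\,n_z$, where
$\Gamma_2=k\,\vartheta(\Gamma_1)\,k^{-1}$. Thus the flows are isomorphic if and
only if the manifolds are isometric.
\end{cor}

Isometries are allowed to reverse orientation here: the flow cannot tell a
manifold from its mirror image. The threshold $1$ for $\delta$ cannot be
lowered; see Remark \ref{r:sharp}.

\smallskip

The difficulty lies in the return times. Ratner's method compares two nearby
orbits at the times when they have drifted a definite distance apart, and it
needs returns to a good set at those times. For $N$ these are supplied in
\cite{MO16} by an equidistribution theorem valid at all large radii. The return
times of $u_t$ form a sparse set, a thickened slice of the limit set, and no
such statement is expected to hold at every scale; see the discussion in
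\cite[\S1]{MO15}. We use the following substitute. Say that a family of
functions $(\varphi_T)$ is {\em bounded in measure} on a set $K$ if
\[
\lim_{A\to\infty}\limsup_{T\to\infty}\ m\{x\in K:\varphi_T(x)>A\}=0 .
\]

\begin{prop}\label{p:returns}
Let $\Gamma$ be admissible. There is a set $K\subset X$ with $0<m(K)<\infty$
such that $S_T(x)=\Leb\{t\in[-T,T]:xu_t\in K\}$ satisfies:

\noindent$(i)$ $S_T(x)\le T^{\delta-1+o(1)}$ as $T\to\infty$, for
$m$--a.e.\ $x$;

\noindent$(ii)$ both $S_T/T^{\delta-1}$ and $T^{\delta-1}/S_T$ are bounded in
measure on $K$.
\end{prop}

Part $(ii)$ plays the role of the window theorem of \cite{MO15}. The upper
bounds come from averaging over directions, as in the energy proof of
Marstrand's projection theorem, which also underlies \cite{MO15}, \cite{Du18}
and \cite{MS19}.

The main new step is Proposition \ref{p:holder}. In any extension of
$(X_1,m_1,u_t)$, the pairs of points of $X_2$ which shear apart only after time
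$R$ have measure polynomially small in $R$. The proof adapts to sparse return
times Ratner's observation that long stretches of closeness are polynomially far
apart \cite{Ra82}. We apply this estimate twice. First, it forces a nonatomic
fibre of a joining to occupy a positive proportion of all scales. We can then
run the shearing argument of \cite{Ra83}, \cite{MO16} at typical scales only,
somewhat as in the low entropy method \cite{Li06}. Second, it shows that a
joining has no small deformations by $P\times P$ other than translations. This
yields all the additional invariance we need.

\smallskip

We prove Proposition \ref{p:returns} in \S\ref{s:returns}, and the estimate for
close pairs in \S\ref{s:shear}. In \S\ref{s:fibres} we show that an ergodic
joining has finite fibres. In \S\ref{s:symm} we show that, suitably normalized,
it is preserved up to scalars by the diagonal action of $P$. In \S\ref{s:end} we
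identify it by comparing two Palm measures, and so prove Theorem \ref{t:main}
and Corollary \ref{c:iso}.

\section{Proof of the return time estimates, Proposition \ref{p:returns}}
\label{s:returns}

We first fix the measures; for this material see \cite{Ro03} and
\cite[\S2]{MO15}. Let $\Gamma$ be admissible. Write $\HH^3=\C\times\R_+$ and
$o=(0,1)$, and let $\PP((\zeta,h),z)=h/(|z-\zeta|^2+h^2)$ be the Poisson kernel.
The Patterson--Sullivan density is a family $(\nu_{o'})_{o'\in\HH^3}$ of finite
measures on $\C\cup\{\infty\}$ with
\[
\gamma_*\nu_{o'}=\nu_{\gamma o'}\quad(\gamma\in\Gamma),\qquad
\frac{\mathrm d\nu_{o'}}{\mathrm d\nu_o}
=\Bigl(\frac{\PP(o',\cdot)}{\PP(o,\cdot)}\Bigr)^\delta .
\]
Because $\wh m$ is finite, the Hopf--Tsuji--Sullivan theorem applies
\cite[Chapter 1]{Ro03}: the density is unique up to a scalar, it has no atoms,
and the diagonal action of $\Gamma$ is ergodic for $\nu_o\otimes\nu_o$.

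For each $g\in G$ there is a unique Radon measure $\mu_g\neq0$ on $\C$ with
\begin{equation}\label{e:mu}
(g^{-1})_*\nu_{go'}=\PP(o',\cdot)^\delta\,\mu_g\qquad
\text{for all }o'\in\HH^3 .
\end{equation}
It depends only on $x=\Gamma g$, and
\begin{equation}\label{e:muscale}
\mu_{xn_z}(E)=\mu_x(z+E),\qquad \mu_{xD_w}(E)=|w|^{-\delta}\mu_x(wE).
\end{equation}
Lift $\nu_o$ to $\mathrm{PSU}(2)$ through $k\mapsto k\infty$, uniformly on the
fibres. In the coordinates $g=kD_{e^s}n_z$, the lifts of $m$ and $\wh m$ to $G$
are respectively
\[
e^{\delta s}\dd z\dd s\dd\nu_o(k)\qquad\text{and}\qquad
e^{\delta s}\dd\mu_{kD_{e^s}}(z)\dd s\dd\nu_o(k).
\]
We scale the density so that $\wh m(X)=1$. The measure $\wh m$ is invariant
under every $D_w$, while
\begin{equation}\label{e:mscale}
m(En_z)=m(E),\qquad m(ED_w)=|w|^{\delta-2}m(E).
\end{equation}
For Borel $f\ge0$ on $X\times\C$ we have
\begin{equation}\label{e:palm}
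\int_X\int_\C f(xn_z,z)\dd\mu_x(z)\dd m(x)
=\int_X\int_\C f(x,z)\dd z\dd\wh m(x).
\end{equation}
On $G$ this is Fubini's theorem on each coset of $N$. It descends to $X$ on
multiplying $f$ by the indicator of a fundamental domain. Formula
\eqref{e:palm} says that $\wh m$ is the Palm measure of $(m,\mu_x)$ in the sense
of Mecke \cite{Me67}. It shows that an $N$--invariant set is $m$--null if and
only if it is $\wh m$--null. Writing $B_T=\{|z|<T\}$, it also gives
\begin{equation}\label{e:mean}
\int\mu_x(B_T)\dd m(x)=\pi T^2 .
\end{equation}

\subsection{Two lemmas}

Let $\|\cdot\|$ denote the largest modulus of the entries of a matrix. Put
\[
\iota(x)=\inf\{\|k-1\|:\ k\in\SL_2(\C),\ k\ne1,\ xk=x\},\qquad
V_T(x)=\int_{B_T}\frac{\mathrm d\mu_x(\zeta)}{1+|\zeta|}.
\]
Since $\Gamma$ is discrete, $0<\iota\le2$.

\begin{lem}\label{l:growth}
$(i)$ For $m$--a.e.\ $x$ we have $\mu_x(B_T)=T^{\delta+o(1)}$ and
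$\iota(xD_T)=T^{o(1)}$ as $T\to\infty$.

\noindent$(ii)$ The families $T^\delta/\mu_x(B_T)$ and $T^{1-\delta}V_T(x)$ are
bounded in measure on every set of finite $m$--measure.
\end{lem}

The second lemma bounds the measure of a set to which orbits return rarely.

\begin{lem}\label{l:rare}
Let $(Z,\omega,u_t)$ be a measure preserving flow, and let $v\mapsto x(v)$ be an
equivariant map $Z\to X$ sending $\omega$ to $m$. Let $E\subset Z$ be measurable
and $T,b,s>0$. Suppose that every $v\in E$ satisfies
\[
\mu_{x(v)}(B_T)\ge bT^\delta,\qquad \Leb\{|t|\le2T:\ vu_t\in E\}\le s .
\]
Then $\omega(E)\le2\pi s\,b^{-1}T^{1-\delta}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:growth}]
Let $\varphi$ be measurable and $\wh m$--a.e.\ finite, with
$\varphi(xD_2)-\varphi(x)$ bounded below. The Birkhoff averages of this
difference converge $\wh m$--a.e., possibly to $+\infty$, in both directions of
time. They telescope, so they converge to $0$ in measure. Hence
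$\varphi(xD_2^l)/l\to0$ as $l\to\pm\infty$, for $\wh m$--a.e.\ $x$.

This applies to $\varphi=\log\iota$, as $\iota(xD_w)\ge\iota(x)/2$ for
$1/2\le w\le2$. It also applies to $\varphi(x)=\log\mu_x(B_1)$, by
\eqref{e:muscale}; here $\varphi$ is finite because $0$ lies in the support of
$\mu_x$ for $\wh m$--a.e.\ $x$. So the assertions in $(i)$ hold
$\wh m$--a.e. By \eqref{e:comm} and \eqref{e:muscale} they define an
$N$--invariant set, so they hold $m$--a.e.

Letting $l\to-\infty$ instead, we get $\mu_x(B_r)=r^{\delta+o(1)}$ as $r\to0$,
for $\wh m$--a.e.\ $x$. Since $\delta>1$, the potential
$W(x)=\int_{B_1}|\zeta|^{-1}\dd\mu_x(\zeta)$ is finite $\wh m$--a.e. For
$T\ge2|z|$, \eqref{e:muscale} gives
\begin{align*}
\mu_{xn_{-z}}(B_T)&\ge\mu_x(B_{T/2})=(T/2)^\delta\mu_{xD_{T/2}}(B_1),\\
V_T(xn_{-z})&\le(1+|z|)\int_{B_{2T}}\frac{\mathrm d\mu_x(\zeta)}{|\zeta|}
=(1+|z|)(2T)^{\delta-1}W(xD_{2T}).
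\end{align*}
Let $x$ have law $\wh m$, and let $z$ be an independent Gaussian. The laws of
$\mu_{xD_{T/2}}(B_1)>0$ and of $W(xD_{2T})<\infty$ do not depend on $T$.
So the two families in $(ii)$ are bounded in measure for the law of $xn_{-z}$.
By \eqref{e:palm} that law is equivalent to $m$, and $(ii)$ follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:rare}]
The function $h(v)=\Leb\{|t|\le T:vu_t\in E\}$ on $Z$ has integral
$2T\omega(E)$. If $h(v)>0$, apply the hypotheses at a point $vu_t\in E$ with
$|t|\le T$. This gives $h(v)\le s$ and $\mu_{x(v)}(B_{2T})\ge bT^\delta$. By
\eqref{e:mean} and Markov's inequality,
$\omega\{h>0\}\le4\pi b^{-1}T^{2-\delta}$. Hence
$2T\omega(E)\le4\pi s\,b^{-1}T^{2-\delta}$.
\end{proof}

\subsection{The proof of Proposition \ref{p:returns}}

Take $K=\{x:\mu_x(B_1)>\kappa\}$, with $\kappa>0$ so small that $m(K)>0$. By
\eqref{e:mean}, $m(K)<\infty$. The rotations $D_w$, $|w|=1$, preserve $K$, $m$
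and $V_T$. Using \eqref{e:comm} and polar coordinates,
\begin{equation}\label{e:rot}
\begin{aligned}
\frac1{2\pi}\int_0^{2\pi}S_T(xD_{e^{i\theta}})\dd\theta
&=\frac1\pi\int_{B_T}1_K(xn_z)\frac{\mathrm dz}{|z|}\\
&\le\frac1{\pi\kappa}\int_{B_T}\mu_x(z+B_1)\frac{\mathrm dz}{|z|}
\le C\,V_{T+1}(x).
\end{aligned}
\end{equation}
The last step uses
$\int_{|z-\zeta|<1}|z|^{-1}\dd z\le C'/(1+|\zeta|)$.

Summing over dyadic annuli, Lemma \ref{l:growth}$(i)$ gives
$V_T(x)\le T^{\delta-1+o(1)}$ a.e. For such $x$, apply Markov's inequality to
\eqref{e:rot} and the Borel--Cantelli lemma along $T=2^l$. As $S_T$ increases
with $T$, we obtain $(i)$ at the point $xD_{e^{i\theta}}$ for a.e.\ $\theta$.
By Fubini's theorem and rotation invariance, $(i)$ holds $m$--a.e.

From \eqref{e:rot} we also get
\[
m\{x\in K:S_T>AT^{\delta-1}\}\le
m\{x\in K:V_{T+1}>A^{1/2}T^{\delta-1}\}+C\,m(K)A^{-1/2}.
\]
So $S_T/T^{\delta-1}$ is bounded in measure, by Lemma \ref{l:growth}$(ii)$.
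For the reciprocal, Lemma \ref{l:rare} with $Z=X$ gives
\[
m\{x\in K:\ S_{2T}(x)\le b^2T^{\delta-1},\ \mu_x(B_T)\ge bT^\delta\}
\le2\pi b .
\]
Let $b\to0$ and use Lemma \ref{l:growth}$(ii)$ again. This proves $(ii)$.
\qed

\smallskip

We record two consequences of $(ii)$. First, $S_T\to\infty$ a.e.\ on $K$, so
the ergodic flow $(X,m,u_t)$ is conservative. Second, since $\delta>1$,
\begin{equation}\label{e:window}
\lim_{\theta\to0}\ \limsup_{T\to\infty}\
m\{x\in K:\ S_{\theta T}(x)\ge\tfrac34S_T(x)\}=0 .
\end{equation}

\section{Shearing and the measure of close pairs}\label{s:shear}

From now on $\Gamma_1,\Gamma_2$ are admissible. The symbols $K$, $S_T$ and
$\delta$ refer to $X_1$.

\subsection{The gap between close stretches}

Let $\OO=\{g\in\SL_2(\C):\|g-1\|\le1/10\}$, which we identify with its image in
$G$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\OO$
define the {\em shearing rate}
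\[
\sigma(g)=\max\bigl(|a-1|,|c|^{1/2}\bigr).
\]
Thus $\sigma(g)=0$ exactly when $g\in N$. From $d=(1+bc)/a$ we get
\begin{equation}\label{e:sigma}
|d-1|\le2\sigma(g),\qquad
\sigma(g)\le\max\bigl(|a-d|,|c|^{1/2}\bigr)\le3\sigma(g).
\end{equation}
If $y'=yg$, then $y'u_t=yu_t\,(u_{-t}gu_t)$, where
\begin{equation}\label{e:shear}
u_{-t}gu_t=\begin{pmatrix}a-tc&b+p_g(t)\\c&d+tc\end{pmatrix},\qquad
p_g(t)=(a-d)t-ct^2 .
\end{equation}

\begin{lem}\label{l:gap}
There is an absolute constant $R_0$ with the following property. Let
$R\ge R_0$ and $L=R^{3/2}$, and let $y\in X_2$ satisfy
$\iota(yD_L)\ge R^{-1/4}$. Let $g,h\in\OO$ have shearing rates in
$(1/(2R),1/R]$. If $|t|\le2L$ and $ygu_t=yu_th$, then $t$ lies within distance
$R$ of a root of $p_g$.
\end{lem}

\begin{proof}
The matrix $k=g\,(u_thu_{-t})^{-1}$ fixes $y$, so $D_L^{-1}kD_L$ fixes $yD_L$.
This conjugation divides the upper right entry by $L$ and multiplies the lower
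left entry by $L$. By \eqref{e:sigma} and \eqref{e:shear}, both $g$ and
$u_thu_{-t}$ have diagonal entries $1+O(R^{-1/2})$, upper right entry $O(R)$
and lower left entry $O(R^{-2})$. Hence $\|D_L^{-1}kD_L-1\|=O(R^{-1/2})$. For
large $R$ this is less than $\iota(yD_L)$, which forces $k=1$. So
$h=u_{-t}gu_t$, and therefore $|p_g(t)|\le1/5$.

Let $a,b,c,d$ be the entries of $g$, and put $\Delta=a-d$. By \eqref{e:sigma},
either $|c|^{1/2}$ or $|\Delta|$ exceeds $1/(2R)$. In the first case
$|t|\,|t-\Delta/c|\le R^2$, and we are done. In the second case, if
$|\Delta-ct|\ge|\Delta|/2$ then $|t|\le2/(5|\Delta|)\le R$. Otherwise
$|ct|\ge|\Delta|/2$, and then $|t-\Delta/c|=|p_g(t)|/|ct|\le R$.
\end{proof}

\subsection{A power bound for close pairs}

Put $\beta=(\delta-1)/7$. For integers $j\ge1$ let
\begin{align*}
K_j&=\{x\in K:\ S_T(x)\le T^{\delta-1+\beta}\text{ and }
\mu_x(B_T)\ge T^{\delta-\beta}\text{ for all }T\ge j\},\\
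Y_j&=\{y\in X_2:\ \iota(yD_T)\ge T^{-1/6}\text{ for all }T\ge j\}.
\end{align*}
By Proposition \ref{p:returns}$(i)$ and Lemma \ref{l:growth}$(i)$, these sets
increase to $K$ and to $X_2$, up to null sets for $m_1$ and $m_2$.

\begin{prop}\label{p:holder}
For each $j$ there is a constant $C_j$ with the following property. Let
$\omega$ be any measure on $X_1\times X_2\times X_2$ which is invariant under
the diagonal action of $u_t$ and has first marginal $m_1$. Then for all $r>0$,
\[
\omega\{(x,y,yg):\ x\in K_j,\ y\in Y_j,\ g\in\OO,\ 0<\sigma(g)\le r\}
\le C_j\,r^\beta .
\]
\end{prop}

\begin{proof}
Let $R\ge\max(R_0,j)$ and $L=R^{3/2}$. Define $E_R$ like the set above, but
with the condition $1/(2R)<\sigma(g)\le1/R$.

Fix $v=(x,y,yg)\in E_R$. We have $\iota(yD_L)\ge L^{-1/6}=R^{-1/4}$. By Lemma
\ref{l:gap}, the times $|t|\le2L$ with $vu_t\in E_R$ lie in two intervals of
length $2R$. If one of these intervals contains such a time $t_0$, then
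$xu_{t_0}\in K_j$. The such times in that interval then have measure at most
$S_{2R}(xu_{t_0})\le(2R)^{\delta-1+\beta}$.

So Lemma \ref{l:rare} applies with $T=L$, $b=L^{-\beta}$ and
$s=2(2R)^{\delta-1+\beta}$. It gives
\[
\omega(E_R)\le C\,R^{\delta-1+\beta}L^{1-\delta+\beta}
=C\,R^{-(\delta-1)/2+5\beta/2}=C\,R^{-\beta}.
\]
For $r\le1/\max(R_0,j)$, sum this over $R=2^l/r$, $l\ge0$. For larger $r$ use
the trivial bound $m_1(K)$.
\end{proof}

\section{The fibres of a joining}\label{s:fibres}

Let $\lambda$ be an ergodic joining, scaled so that its first marginal is
$m_1$. Disintegrate it over $X_1$ into probability measures $\lambda_x$ on
$X_2$. For each $t$ and a.e.\ $x$, the measure $\lambda_{xu_t}$ is the translate
of $\lambda_x$ by $u_t$. We write $\lambda\cdot(g,h)$ for the image of $\lambda$
under $(x,y)\mapsto(xg,yh)$, and $\propto$ for proportionality of measures.

\subsection{Generic points}

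The measure $\lambda$ is Radon, and it is conservative because $m_1$ is. By
Hopf's ratio ergodic theorem (see \cite{Aa97}), for $f\in L^1(\lambda)$ and
$\lambda$--a.e.\ $(x,y)$,
\begin{equation}\label{e:hopf}
\lim_{T\to\infty}\frac1{S_T(x)}\int_{-T}^Tf(xu_t,yu_t)\dd t
=\frac{\lambda(f)}{m_1(K)} .
\end{equation}
Call $(x,y)$ {\em generic} if \eqref{e:hopf} holds for all
$f\in C_c(X_1\times X_2)$. Almost every point is generic. The first assertion
of the next lemma has a counterpart for $N$--joinings in \cite{MO16}.

\begin{lem}\label{l:generic}
Let $z\ne0$. Then $\lambda\cdot(1,n_z)\ne\lambda$, and two points $(x,y)$ and
$(x,yn_z)$ cannot both be generic.
\end{lem}

\begin{proof}
Suppose both points are generic. As $n_z$ commutes with $u_t$, \eqref{e:hopf}
gives $\lambda\cdot(1,n_z)=\lambda$. So it is enough to exclude this equality.

If it holds, the projection of $\lambda|_{K\times X_2}$ to $X_2$ is a finite
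nonzero $n_z$--invariant measure, absolutely continuous with respect to $m_2$.
Translating it by $D_z$ makes it $u_1$--invariant, and averaging over
$t\in[0,1]$ makes it invariant under the flow. By \eqref{e:erg}, $m_2$ is then
finite, and hence $P$--invariant by \eqref{e:mscale}.

By Ratner's theorem \cite{Ra91}, a finite ergodic $u_t$--invariant measure is
carried by a single orbit of its stabilizer in $G$. That stabilizer therefore
contains a lattice and is unimodular. As $P$ is a maximal subgroup of $G$ and
is not unimodular, $m_2$ is $G$--invariant. This makes $\Gamma_2$ a lattice, a
contradiction.
\end{proof}

\subsection{Finiteness of the fibres}

\begin{prop}\label{p:finite}
There is an integer $q\ge1$ such that, for a.e.\ $x$, the measure $\lambda_x$ is
uniform on a set $F(x)\subset X_2$ of $q$ points.
\end{prop}

\begin{proof}
The function $(x,y)\mapsto\lambda_x(\{y\})$ is invariant, hence
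$\lambda$--a.e.\ constant. If the constant is positive we are done. So suppose
that a.e.\ $\lambda_x$ is nonatomic.

\smallskip
{\em Step 1: good sets.} Choose a compact set $Q\subset K\times X_2$ of generic
points with $\lambda(Q)>\frac78m_1(K)$. By compactness and Lemma
\ref{l:generic}, there is a function $\eta$ with $\eta(\ep)\to0$ as $\ep\to0$
such that, for $k\in\SL_2(\C)$ and $|z|\le20$,
\begin{equation}\label{e:compact}
(x,y),(x,yk)\in Q\ \text{ and }\ \|k-n_z\|\le\ep
\quad\Longrightarrow\quad|z|\le\eta(\ep).
\end{equation}
Apply \eqref{e:hopf} to $1_Q$. We find $T_0$ and a compact set $Q'\subset Q$ of
positive measure such that
\begin{equation}\label{e:often}
\Leb\{|t|\le T:(xu_t,yu_t)\in Q\}\ge\tfrac78S_T(x)
\qquad\text{for }(x,y)\in Q',\ T\ge T_0 .
\end{equation}
Shrinking $Q'$, we may assume that $Q'\subset K_j\times(Y_j\cap y_0\OO_0)$ for
some $j$ and $y_0$. Here $\OO_0\subset\OO$ is a neighbourhood of $1$ with
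$\OO_0^{-1}\OO_0\subset\OO$, on which $h\mapsto y_0h$ is injective. Let $Q'_x$
denote the fibre of $Q'$ over $x$.

Let $y=y_0h$ and $y'=y_0h'$, where $h,h'\in\OO_0$ have entries $a,b,c,d$ and
$a',b',c',d'$. Put
\[
\rho(y,y')=|a-a'|+|c/a-c'/a'|^{1/2}.
\]
This is a doubling pseudometric: there is an absolute constant $M$ such that
every set of diameter at most $r$ is a union of $M$ sets of diameter at most
$r/2$. The first column $(a_g,c_g)$ of $g=h^{-1}h'$ satisfies
$c_g=aa'(c'/a'-c/a)$ and $a'-a=a(a_g-1)+bc_g$. Consequently
\begin{equation}\label{e:rho}
\tfrac13\sigma(g)\le\rho(y,yg)\le3\sigma(g)<1 .
\end{equation}

\smallskip
{\em Step 2: few scales are occupied.} For $l\ge0$, let $A_l\subset K$ be the
set of $x$ such that $Q'_x$ contains two points with
$2^{-l-1}<\rho\le2^{-l}$. We claim that $m_1(A_l)\to0$.

Put $R=2^l$, let $x\in A_l$, and let $y$ and $yg$ be two such points. Then
$1/(6R)<\sigma(g)\le3/R$. By \eqref{e:sigma}, the largest modulus of a
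coefficient of the polynomial $s\mapsto p_g(Rs)$ lies between $1/36$ and $9$.

Call $t$ a {\em common return} if both $(xu_t,yu_t)$ and $(xu_t,ygu_t)$ belong
to $Q$. Let $b_g$ be the upper right entry of $g$. For $|t|\le R$ and
$z=b_g+p_g(t)$, \eqref{e:shear} gives $|z|\le20$ and
$\|u_{-t}gu_t-n_z\|\le15/R$. Using \eqref{e:compact} at the times $0$ and $t$,
we find that
\begin{equation}\label{e:small}
|p_g(t)|\le2\eta(15/R)\qquad\text{for every common return }|t|\le R .
\end{equation}

Fix $\theta\in(0,1/2)$. Suppose there are common returns $t_1,t_2$ with
\[
\theta^3R<|t_1|\le\theta^2R,\qquad \theta R<|t_2|\le R .
\]
The points $0$, $t_1/R$, $t_2/R$ of $[-1,1]$ are $\theta^3$--separated. By
\eqref{e:small} and Lagrange interpolation, the coefficients of $p_g(Rs)$ are
then $O(\theta^{-6}\eta(15/R))$. This is impossible once $l$ is large in terms
of $\theta$.

Hence for one of the values $T=R$ and $T=\theta^2R$ there is no common return
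with $\theta T<|t|\le T$. On the other hand, returns to $Q$ occur only when
$xu_t\in K$. So by \eqref{e:often} the common returns in $[-T,T]$ have measure
at least $\frac34S_T(x)$, provided $\theta^2R\ge T_0$. It follows that
$S_{\theta T}(x)\ge\frac34S_T(x)$. Letting $l\to\infty$ and then $\theta\to0$,
the claim follows from \eqref{e:window}.

\smallskip
{\em Step 3: too many close pairs.} Let
$I_J(x)=\#\{0\le l<J:x\in A_l\}$. By Step 2, $I_J/J\to0$ in $L^1(m_1)$. If
$x\notin A_l$, every subset of $Q'_x$ of diameter at most $2^{-l}$ has diameter
at most $2^{-l-1}$. By induction, $Q'_x$ can be partitioned into at most
$M^{I_J(x)}$ Borel sets of diameter at most $2^{-J}$. The Cauchy--Schwarz
inequality gives
\[
(\lambda_x\otimes\lambda_x)\{(y,y')\in Q'_x\times Q'_x:\ \rho(y,y')\le2^{-J}\}
\ge M^{-I_J(x)}\lambda_x(Q'_x)^2 .
\]
A pair with $\rho(y,y')=0$ has $y'\in yN$ by \eqref{e:rho}, and so $y'=y$ by
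Lemma \ref{l:generic}. These pairs form a null set, since $\lambda_x$ is
nonatomic.

Now integrate over $x$, and apply Proposition \ref{p:holder} to the measure
with first marginal $m_1$ and fibres $\lambda_x\otimes\lambda_x$. For each
$\ep>0$ and all large $J$ we obtain
\[
C_j(3\cdot2^{-J})^\beta\ \ge\
\tfrac12M^{-\ep J}\int\lambda_x(Q'_x)^2\dd m_1(x).
\]
The integral is positive, so this is false when $M^\ep<2^\beta$ and $J$ is
large.
\end{proof}

\section{The symmetries of a joining}\label{s:symm}

\subsection{Small deformations are translations}

\begin{prop}\label{p:local}
There is a neighbourhood of $(1,1)$ in $P\times P$ with the following property.
If $(g,h)$ belongs to it and $\lambda\cdot(g,h)$ is invariant under the flow,
then $\lambda\cdot(g,h)\propto\lambda\cdot(1,n_z)$ for some $z\in\C$.
\end{prop}

\begin{proof}
Let $(g_l,h_l)\to(1,1)$ in $P\times P$, with each $\lambda\cdot(g_l,h_l)$
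invariant. It suffices to prove the conclusion for all large $l$. By
\eqref{e:mscale}, a multiple $\lambda^l$ of this measure has first marginal
$m_1$. Its fibre $\lambda^l_x$ is uniform on $F_l(x)=F(xg_l^{-1})h_l$.

Choose measurably a point $f(x)\in F(x)$, and put $f_l(x)=f(xg_l^{-1})h_l$. By
Lusin's theorem and \eqref{e:mscale}, $f_l\to f$ in measure on $K$. Fix $j$ such
that $A=\{x\in K_j:f(x)\in Y_j\}$ has positive measure. Then fix $r>0$ with
$C_jr^\beta<m_1(A)/(2q^2)$.

The set $\OO_r=\{g\in\OO:\sigma(g)\le r\}$ is a neighbourhood of $1$. So for
large $l$ we have $f_l(x)\in f(x)\OO_r$ on at least half of $A$. Let $\omega$
be the invariant measure with first marginal $m_1$ and fibres
$\lambda_x\otimes\lambda^l_x$. Each fibre gives mass $q^{-2}$ to the pair
$(f(x),f_l(x))$, whence
\[
\omega\{(x,y,yg):\ x\in K_j,\ y\in Y_j,\ g\in\OO_r\}
\ge\frac{m_1(A)}{2q^2}>C_jr^\beta .
\]
By Proposition \ref{p:holder}, part of this mass comes from elements with
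$\sigma(g)=0$. In other words, the set
\[
\mathcal Z(x)=\{z\in\C:\ F(x)n_z\cap F_l(x)\ne\emptyset\}
\]
is nonempty for a set of $x$ of positive measure.

The Patterson--Sullivan measure has no atoms, so it does not charge the
parabolic fixed points. Thus $N$ acts freely at $m_2$--a.e.\ point, and
$\mathcal Z(x)$ is a.e.\ finite. It is also invariant under the flow, so by
\eqref{e:erg} it equals a fixed nonempty set a.e. Take $z$ in that set. Then
$\{(x,y):yn_z\in F_l(x)\}$ is invariant and has positive $\lambda$--measure, so
it is conull. Hence $F(x)n_z\subset F_l(x)$ a.e. Both sets have $q$ points, so
$\lambda^l=\lambda\cdot(1,n_z)$.
\end{proof}

\subsection{Invariance under the parabolic group}

Complex conjugation fixes $u_t$ and sends $n_z$ to $n_{\bar z}$. It carries
$(X_2,m_2)$ to the corresponding space for the admissible group
$\overline\Gamma_2$. Applying it in the second coordinate, or translating by
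some $(1,n_z)$, takes ergodic joinings to ergodic joinings. These operations
also take finite cover joinings to finite cover joinings, and they are
invertible.

\begin{prop}\label{p:P}
After these operations we may assume that $\delta_1=\delta_2$, that
$\lambda\cdot(n_z,n_z)=\lambda$ for all $z\in\C$, and that
\begin{equation}\label{e:lambdascale}
\lambda\cdot(D_w,D_w)=|w|^{2-\delta}\lambda\qquad\text{for all }w\in\C^* .
\end{equation}
\end{prop}

\begin{proof}
Consider the closed subgroup
$\LL=\{(z,z')\in\C^2:\lambda\cdot(n_z,n_{z'})=\lambda\}$. The measure
$\lambda\cdot(n_z,1)$ is invariant under the flow and has first marginal $m_1$.
For small $z$ it therefore equals some $\lambda\cdot(1,n_{z'})$, by Proposition
\ref{p:local}. So $\LL$ projects onto the first factor. This projection is
injective by Lemma \ref{l:generic}. Thus $\LL$ is the graph of an additive map
$\alpha:\C\to\C$. The graph is closed, so $\alpha$ is Borel and hence
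$\R$--linear. Also $\alpha(1)=1$.

For $w$ near $1$ let $\lambda^w=\lambda\cdot(D_w,D_{\alpha(w)})$. By
\eqref{e:comm}, the pair $(n_z,n_{z'})$ preserves $\lambda^w$ if and only if
\begin{equation}\label{e:stab}
\alpha(wz)=\alpha(w)z' .
\end{equation}
This holds when $z=z'$ is real, so $\lambda^w$ is invariant under the flow. By
Proposition \ref{p:local},
\begin{equation}\label{e:deform}
\lambda^w\propto\lambda\cdot(1,n_{z(w)})\qquad\text{for some }z(w)\in\C.
\end{equation}
The right side is preserved by every $(n_z,n_{\alpha(z)})$. So \eqref{e:stab}
yields $\alpha(wz)=\alpha(w)\alpha(z)$ for all $z$ and all $w$ near $1$, and by
linearity for all $w$. In particular $\alpha(i)^2=-1$. Therefore $\alpha$ is the
identity or complex conjugation. In the latter case we conjugate the second
coordinate, and so we may assume that $\alpha$ is the identity.

Let $H$ be the group of $(g,h)\in P\times P$ with
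$\lambda\cdot(g,h)\propto\lambda$. By \eqref{e:deform}, for $w$ near $1$ there
is $\chi(w)\in D_wN$ with $(D_w,\chi(w))\in H$. Taking products, the same holds
for all $w\in\C^*$. The element $\chi(w)$ is unique. Indeed, an element
$(1,n_z)$ of $H$ preserves the first marginal, so it preserves $\lambda$, and
then $z=0$ by Lemma \ref{l:generic}.

Hence $\chi$ is a homomorphism from $\C^*$ to the group $P$ of affine maps of
$\C$. The map $\chi(2)$ has a unique fixed point $z_0\in\C$. Every $\chi(w)$
commutes with $\chi(2)$ and so fixes $z_0$; that is,
$\chi(w)=n_{z_0}D_wn_{-z_0}$. Replacing $\lambda$ by $\lambda\cdot(1,n_{z_0})$,
we get $\lambda\cdot(D_w,D_w)\propto\lambda$. By \eqref{e:mscale}, the first
marginal shows that the factor is $|w|^{2-\delta_1}$, and the second shows that
it is $|w|^{2-\delta_2}$.
\end{proof}

\section{Identification of the joining: proofs of Theorem \ref{t:main} and
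Corollary \ref{c:iso}}\label{s:end}

We normalize $\lambda$ as in Proposition \ref{p:P}. Put $Z=X_1\times X_2$, and
let $G$ act diagonally on the points $v=(x,y)$ of $Z$.

\subsection{Two Palm measures}

\begin{lem}\label{l:same}
There is $c>0$ such that $\mu_x=c\,\mu_y$ for $\lambda$--a.e.\ $(x,y)$.
\end{lem}

\begin{proof}
Write $\mu^1_v=\mu_x$ and $\mu^2_v=\mu_y$. For $i=1,2$, the left side of
\begin{equation}\label{e:palm2}
\int_Z\int_\C f(vn_z,z)\dd\mu^i_v(z)\dd\lambda(v)
=\int_Z\int_\C f(v,z)\dd z\dd\wh\lambda_i(v)
\end{equation}
defines a measure on $Z\times\C$. It is invariant under translations in $z$, by
\eqref{e:muscale} and the $N$--invariance of $\lambda$. By \eqref{e:palm}, its
projection to $\C$ is a positive finite multiple of Lebesgue measure. So there
is a finite nonzero measure $\wh\lambda_i$ on $Z$ for which \eqref{e:palm2}
holds.

For $T>0$, apply \eqref{e:palm2} to the function $f(vD_T,z/T)$. By
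\eqref{e:comm}, \eqref{e:muscale} and \eqref{e:lambdascale}, this multiplies the
left side by $T^\delta T^{2-\delta}=T^2$. The right side becomes
$T^2\iint f(vD_T,z)\dd z\dd\wh\lambda_i(v)$. Hence $\wh\lambda_i$ is invariant
under the frame flow.

We now use Hopf's argument. For $\varphi\in C_c(Z)$ put
\[
\varphi^*(v)=\limsup_{T\to\infty}\frac1{\log T}
\int_1^T\varphi(vD_s)\frac{\mathrm ds}s .
\]
By \eqref{e:comm} and uniform continuity, $\varphi^*$ is $N$--invariant. As
$\lambda$ is ergodic, $\varphi^*$ is constant off an $N$--invariant
$\lambda$--null set. By \eqref{e:palm2} that set is null for both measures
$\wh\lambda_i$. Birkhoff's theorem then identifies the constant with
$\wh\lambda_i(\varphi)/\wh\lambda_i(Z)$, for $i=1$ and for $i=2$. Thus
$\wh\lambda_1=c\,\wh\lambda_2$ for some $c>0$.

Finally, take $f(v,z)=1_E(vn_{-z})1_B(z)$ in \eqref{e:palm2}. This gives
$\int_E\mu_x(B)\dd\lambda=c\int_E\mu_y(B)\dd\lambda$ for all Borel sets
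$E\subset Z$ and $B\subset\C$, and the lemma follows.
\end{proof}

\subsection{The common cover}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\nu^1,\nu^2$ be the two Patterson--Sullivan densities. For
$\lambda$--a.e.\ $(\Gamma_1g,\Gamma_2h)$, Lemma \ref{l:same} and \eqref{e:mu}
show that $k=hg^{-1}$ satisfies
\begin{equation}\label{e:k}
k_*\nu^1_{o'}=c\,\nu^2_{ko'}\qquad\text{for all }o'\in\HH^3 .
\end{equation}
The solutions of \eqref{e:k} form a coset of the closed group
\[
\wh\Gamma=\{k\in G:\ k_*\nu^1_{o'}=\nu^1_{ko'}\text{ for all }o'\},
\]
which contains $\Gamma_1$. The Lie algebra of $\wh\Gamma$ is invariant under
$\Gamma_1$, so by Zariski density it is an ideal. Thus $\wh\Gamma$ is discrete
or equal to $G$. In the second case the lift of $\wh m_1$ to $G$ would be left
invariant, and $\Gamma_1$ would be a lattice because $\wh m_1$ is finite. So
\eqref{e:k} has only countably many solutions.

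By ergodicity, $\lambda$ is therefore carried by a single orbit
$\{(\Gamma_1g,\Gamma_2kg):g\in G\}$. This orbit is a copy of
$\Gamma_0\backslash G$, where $\Gamma_0=\Gamma_1\cap k^{-1}\Gamma_2k$. For a.e.\
$g$, with respect to the lift of $m_1$, the set
\[
\Phi(g)=\{\Gamma_0\gamma\in\Gamma_0\backslash\Gamma_1:\
\Gamma_2k\gamma g\in F(\Gamma_1g)\}
\]
has $q$ elements. It satisfies $\Phi(\gamma g)=\Phi(g)\gamma^{-1}$ for
$\gamma\in\Gamma_1$.

By Proposition \ref{p:P}, for each $p\in P$ we have $F(xp)=F(x)p$ a.e., and so
$\Phi(gp)=\Phi(g)$ a.e. The lift of $m_1$ is in the Haar measure class along the
cosets of $P$. By Fubini's theorem, $\Phi(g)=\Phi_0(g\infty)$ a.e.\ for a map
$\Phi_0$ defined $\nu^1_o$--a.e.

The set $\{(\xi,\xi'):\Phi_0(\xi)=\Phi_0(\xi')\}$ is $\Gamma_1$--invariant. It
has positive $\nu^1_o\otimes\nu^1_o$--measure, since $\Phi_0$ takes countably
many values. By ergodicity it is conull, and $\Phi_0$ is a.e.\ constant. Its
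value is a nonempty $\Gamma_1$--invariant subset of
$\Gamma_0\backslash\Gamma_1$, so it is all of $\Gamma_0\backslash\Gamma_1$.

Thus $[\Gamma_1:\Gamma_0]=q$, and $\lambda$ is a multiple of the lift of $m_1$
to the finite cover $\Gamma_0\backslash G$. That lift is the Burger--Roblin
measure of $\Gamma_0$. Exchanging the two factors in Proposition \ref{p:finite}
and in the argument just given, we see that $\Gamma_0$ also has finite index in
$k^{-1}\Gamma_2k$. So $\lambda$ is a finite cover joining. The same is then true
of the joining we started from before the normalization.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iso}]
$(i)$ Every isometry of $\HH^3$ is an element of $G$, possibly composed with
complex conjugation. So a finite cover joining exists exactly when the manifolds
have isometric finite covers. By Theorem \ref{t:main}, it remains to see that
the existence of a joining implies that of an ergodic one.

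Any joining is conservative; decompose it into ergodic components. Fix strictly
positive functions $f_i\in L^1(m_i)$, $i=1,2$. Almost every component $\lambda'$
integrates both. Compare Hopf's ratio theorem for $\lambda'$ with the same
theorem for $m_i$. For almost every $\lambda'$ this gives
$\lambda'(f)/\lambda'(f_i)=m_i(f)/m_i(f_i)$ for all $f$ in a countable
determining family of functions on $X_i$. So almost every component is a
joining.

$(ii)$ The measure $\psi_*m_1$ is $\sigma$--finite, invariant and equivalent to
$m_2$. By \eqref{e:erg} it is a multiple of $m_2$. Hence the graph of $\psi$
carries an ergodic joining, which has the form \eqref{e:cover}. Both of its
projections are a.e.\ one--to--one, so
$\Gamma_1=\Gamma_0=\vartheta(k^{-1}\Gamma_2k)$, and $\psi$ is as stated.
Conversely, each map of that form is an isomorphism of the flows.
\end{proof}

\begin{rem}\label{r:sharp}
Suppose that $\Gamma$ is Zariski dense, with $\wh m$ finite and $\delta<1$. Then
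$m$--almost every unipotent orbit diverges \cite[Theorem 1.4]{MS19}. The flow is
therefore totally dissipative, and is isomorphic, with preservation of measure
class, to translation on $\R\times[0,1]$. All these flows are isomorphic to one
another, so Corollary \ref{c:iso}$(ii)$ fails below the exponent $1$.

For Zariski dense convex cocompact groups with $\delta=1$, the flow is recurrent
\cite{Du19}. Our exponent $\beta$ vanishes there, and we make no claim about
that case.
\end{rem}

\end{document}
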